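\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{booktabs}
\usepackage{xspace}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\ensuremath{\mathsf{OPT}}\xspace}
\newcommand{\TAP}{\ensuremath{\mathsf{TAP}}\xspace}
\newcommand{\WTAP}{\ensuremath{\mathsf{WTAP}}\xspace}
\newcommand{\LP}{\ensuremath{\mathsf{LP}}\xspace}
\newcommand{\cin}{c^{\mathsf{in}}}
\newcommand{\ccr}{c^{\mathsf{cr}}}
\DeclareMathOperator{\apex}{apex}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}

\title{A $1.32$-Approximation Algorithm for Weighted Tree Augmentation via Parametric Local Search}
\author{Claude}
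\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In the weighted tree augmentation problem (\WTAP), a tree has to be made $2$-edge-connected by buying additional edges, called \emph{links}, at minimum total cost. The special case of unit costs is known as \TAP.

For link costs between $1$ and a constant, (Fiorini, Gro\ss, K\"onemann and Sanit\`a, SODA~'18) obtained a $(\frac32+\eps)$-approximation. The same factor was later reached for arbitrary costs by (Traub and Zenklusen, JACM~'25). The best factor in the literature is $1.49$, by a randomized algorithm of (Cohen-Addad, Drygala, Klein and Svensson, arXiv~'26).

We give a deterministic $1.32$-approximation for \WTAP with arbitrary nonnegative costs. The algorithm is a local search whose potential has two parameters, one for the links passing through the root and one for the links that turn below it. We prove a new exchange inequality for its local optima. With fixed parameters, this inequality gives the factor $\frac43+\eps$. Changing the parameters slowly during the search takes us below $\frac43$.
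\end{abstract}

\section{Introduction}

Tree augmentation asks for the cheapest way to protect a tree network against the failure of one edge. It is among the most basic $\mathsf{APX}$-hard problems in network design, and for decades no factor below $2$ was known for its weighted version.

Adjiashvili~\cite{Adj} broke this barrier for costs in $[1,M]$, where $M$ is a constant. He decomposes the instance into rooted trees in which every branch at the root is small. Such a tree can be solved optimally, except that the \emph{cross-links}, which join different branches, are paid for twice. Fiorini, Gro\ss, K\"onemann and Sanit\`a~\cite{FGKS} used Chv\'atal-Gomory cuts to pay twice for the \emph{in-links} instead, which stay within one branch. The better of the two solutions is a $(\frac32+\eps)$-approximation. Traub and Zenklusen~\cite{TZ} obtained this factor for all costs by local search, and Cohen-Addad, Drygala, Klein and Svensson~\cite{CDKS} recently lowered it to $1.49$.

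\paragraph*{Our results.}
We bring the distinction between in-links and cross-links into local search. A link of either kind consists of two vertical \emph{halves}, and we allow a solution to contain a single half at the full price of the link. For $s,t\in[0,1]$, the \emph{potential} of a solution $F$ is
\[
 \Phi_{s,t}(F) := c(F) + (1-s)\,\cin(F) + (1-t)\,\ccr(F),
\]
where $\cin(F)$ and $\ccr(F)$ are the costs of the in-links and cross-links that $F$ contains in full. Three choices of the parameters are of special interest:
\begin{itemize}
\item For $s=t=1$, the potential is the cost.
\item For $s=t=\frac12$, it is essentially the potential of~\cite{TZ}.
\item For $t=0$, it can be minimized exactly on \emph{simple} instances, in which costs are bounded and every branch at the root can be covered by a bounded number of links.
\end{itemize}
We call a solution \emph{stable} if no exchange of a bounded number of links noticeably decreases its potential. Precise definitions are in Section~\ref{sec:prelim}. Our main technical result compares a stable solution with a nearly optimal solution $R$.

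\begin{restatable}{theorem}{Exchange}\label{thm:exchange}
For all $M,K\geq 1$ and $\eta\in(0,1)$ there is an integer $N$ with the following property. Let $R$ be a solution minimizing $\Phi_{1-\eta,1-\eta}$ in an $(M,K)$-simple instance. If $s,t\in[0,1-\eta]$ and $F$ is $(N,\eta)$-stable for $\Phi=\Phi_{s,t}$, then
\begin{align*}
 \Phi(F)-\Phi(R) &\leq \frac s2\,\cin(F) + t\,\ccr(F) + 3\eta\,\OPT, \tag{A}\\
 \Phi(F)-\Phi(R) &\leq \max\Big\{\frac s2,\frac{2-s}{4}\Big\}\,\cin(F) + \frac{2-t}{4}\,\ccr(F) + 3\eta\,\OPT. \tag{B}
\end{align*}
\end{restatable}

The analysis in~\cite{TZ} accounts for the two halves of a link separately. We gain by finding exchanges that remove both halves at once. The difficulty is that an exchange that removes many links may remove all links covering some edge. Most of the proof of (B) is devoted to controlling these edges.

For $s=t=\frac23$, inequality (B) yields $c(F)\leq\frac43c(R)+3\eta\,\OPT$. To do better, we let the parameters follow a curve $(s(w),t(w))$ that ends in $(1,1)$, and we keep the solution stable along the way. We choose the curve so that $ws'(w)$ and $wt'(w)$ are the two coefficients in (A) or in (B). Up to small errors, the difference $\Delta=\Phi(F)-\Phi(R)$ then satisfies
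\[
 (w\Delta)' \leq ws'(w)\,\cin(R) + wt'(w)\,\ccr(R),
\]
whose right-hand side does not depend on $F$. Integration gives a factor below $1.32$ on simple instances. Since arbitrary instances reduce to simple ones at an arbitrarily small loss, we obtain our main result.

\begin{restatable}{theorem}{Main}\label{thm:main}
There is a deterministic polynomial time $1.32$-approximation algorithm for \WTAP with arbitrary nonnegative link costs.
\end{restatable}

This improves the factor of~\cite{FGKS} and removes its assumption on the costs. It also improves the factor of~\cite{CDKS}, without randomization. Unlike these two results, ours compares the solution with the integral optimum and does not bound the integrality gap of an \LP. The exponent of the running time is a very large constant, and we do not claim that $1.32$ is best possible.

\paragraph*{Related work.}
Frederickson and J\'aJ\'a~\cite{FJ} gave the first $2$-approximation for \WTAP. Kortsarz, Krauthgamer and Lee~\cite{KKL} proved that \TAP is $\mathsf{APX}$-hard. Cohen and Nutov~\cite{CN} obtained the factor $1+\ln 2$ for trees of constant radius. Traub and Zenklusen~\cite{TZ} extended their approach to all trees before improving it to $\frac32+\eps$. The dependency structure underlying these two papers is also our starting point, see Lemma~\ref{lem:parts}.

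For \TAP, the factor $\frac32$ of Kortsarz and Nutov~\cite{KN} was improved to $1.458$ by Grandoni, Kalaitzis and Zenklusen~\cite{GKZ} and to $1.393$ by Cecchetto, Traub and Zenklusen~\cite{CTZ}. Both improvements develop the decomposition of~\cite{Adj} into a reduction to so-called $k$-wide instances, which are close to our simple instances. A recent preprint of Kortsarz~\cite{Kor} presents a $\frac43$-approximation for \TAP.

The standard cut \LP cannot certify factors in our range. Its integrality gap is at least $\frac32$ by Cheriyan et al.~\cite{CKKK}, and it is below $1.86$ by Alimi, Byrka and M\"omke~\cite{ABM}.

\section{Preliminaries}\label{sec:prelim}

A link $\ell$ \emph{covers} the edges of the tree path $P_\ell$ between its endpoints. For a set $X$ of links, $P(X)$ denotes the set of edges that they cover. We use the usual covering formulation of the problem.

\medskip
\noindent\framebox{\parbox{0.97\textwidth}{
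\textsf{Weighted Tree Augmentation Problem (\WTAP)}\\[1mm]
\emph{Input}: A tree $G=(V,E)$, a set $L$ of links on $V$, and costs $c\in\mathbb{Q}_{\geq0}^L$.\\
\emph{Output}: A set $F\subseteq L$ of minimum cost with $P(F)=E$.}}
\medskip

A \emph{solution} is a multiset of links covering $E$. We assume that one exists and denote the minimum cost by \OPT. When tree edges are contracted, links keep their costs and loops are deleted.

\paragraph*{Links and halves.}
The tree has a root $r$. A path is \emph{vertical} if one of its ends is an ancestor of the other. The highest node of $P_\ell$ is $\apex(\ell)$. We call $\ell$ an \emph{up-link} if $P_\ell$ is vertical, and \emph{two-sided} otherwise. A two-sided link is a \emph{cross-link} if its apex is $r$, and an \emph{in-link} otherwise. In contrast to~\cite{FGKS}, we do not count up-links as in-links.

The \emph{halves} of a two-sided link $\ell$ are the two up-links joining its apex to its endpoints. Each has cost $c_\ell$. We may assume that they belong to $L$, as they can be replaced by $\ell$ in the end. An up-link is its own only half. The lower end of a half is its \emph{foot}.

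\begin{observation}\label{obs:vertical}
Let $Q_1,\dots,Q_n$ be vertical paths.
\begin{enumerate}
\item The union of their edges can be partitioned into possibly empty vertical paths $Q_i'\subseteq Q_i$. If the top node of $Q_1$ has minimum depth, we can take $Q_1'=Q_1$.
\item The paths can be colored with two colors so that every edge lying on at least two paths lies on paths of both colors.
\end{enumerate}
\end{observation}

\begin{proof}
Sort the paths by increasing depth of their top nodes. An earlier path that shares edges with $Q_i$ shares a top segment of $Q_i$. Take an earlier path for which this segment is longest. Remove the segment to get $Q_i'$, and give $Q_i$ the color opposite to that path. If there is no such path, let $Q_i'=Q_i$ and use either color.
\end{proof}

\paragraph*{Branches and simple instances.}
The \emph{branch} with \emph{top edge} $e$ consists of $e$ and all edges below it. It is \emph{principal} if $e$ is incident to $r$. Every half lies in a single principal branch. An instance is \emph{$(M,K)$-simple} if all costs lie in $[1,M]$ and every principal branch can be covered by at most $K$ links.

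\paragraph*{Moves and stable solutions.}
Fix $s$ and $t$. Let $\sigma_\ell:=s$ for an in-link and $\sigma_\ell:=t$ for a cross-link. The potential $\Phi=\Phi_{s,t}$ is additive, with $\Phi(\ell)=c_\ell$ for an up-link and $\Phi(\ell)=(2-\sigma_\ell)c_\ell$ for a two-sided link.

A \emph{move} adds some links to a solution $F$ and \emph{drops} some halves of links of $F$, such that the result is again a solution. A link that loses all of its halves is removed. A two-sided link that loses one half is replaced by its other half. Thus dropping an up-link saves $c_\ell$ in potential. For a two-sided link, each dropped half saves $(1-\sigma_\ell)c_\ell$, and a further $\sigma_\ell c_\ell$ is saved if both are dropped in the same move.

The \emph{size} of a move is the number of added links plus the number of dropped halves. We call $F$ \emph{$(N,\eta)$-stable} if no move of size at most $N$ decreases the potential by $\eta$ or more.

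We build moves from the following lemma. It is a simple form of the dependency graph argument of~\cite{CN,TZ}, and we include its proof in Appendix~\ref{app:parts}. A link or half \emph{meets} an edge set if it covers one of its edges.

\begin{restatable}{lemma}{Parts}\label{lem:parts}
Let $F$ and $R$ be solutions, let $Y$ be a branch with top edge $e$, and let $h_0$ be a half of $F$ covering $e$. The links of $R$ meeting $Y$ can be partitioned into \emph{parts}, and each half of $F$ meeting $Y$ can be assigned to a part, such that:
\begin{enumerate}
\item Each part contains at most one link covering $e$, and the part of $h_0$ contains one.
\item If we add any collection of parts to $F$ and drop any of the halves assigned to them, then $Y$ remains covered.
\end{enumerate}
\end{restatable}

\section{Two Exchange Inequalities}\label{sec:exchange}

The goal of this section is to prove Theorem~\ref{thm:exchange}, which we recall.

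\Exchange*

Let $k:=\lceil 2KM/\eta\rceil$, and let $m$ be the number of principal branches. The size of every move below is bounded in terms of $M$, $K$ and $\eta$, and we let $N$ be such a bound.

\begin{observation}\label{obs:basic}
Every half of $F$ covers an edge that no other half of $F$ covers. Every principal branch contains at most $k$ halves of $F$ and at most $k$ halves of $R$. Moreover, $m\leq2\,\OPT$ and $|R|\leq c(R)\leq(1+\eta)\OPT$.
\end{observation}

\begin{proof}
Dropping a half saves at least $\eta$, which gives the first statement. Suppose that a principal branch contains $k+1$ halves of $F$. We can drop them and cover the branch by at most $2K$ up-links. This decreases the potential by at least $(k+1)\eta-2KM\geq\eta$, a contradiction. The same argument applies to $R$. Finally, each link costs at least $1$ and covers at most two edges at $r$, and $c\leq\Phi_{1-\eta,1-\eta}\leq(1+\eta)c$.
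\end{proof}

Both inequalities are proved by averaging. We partition $R$ into \emph{components} and construct a family of moves with nonnegative weights. Each move adds one or more components, and each component is added with total weight exactly $2$. For $\ell\in F$, let $\loss(\ell)$ be $2\Phi(\ell)$ minus the weighted sum of the savings at $\ell$. The moves have total weight at most $2|R|\leq4\,\OPT$, and each decreases the potential by less than $\eta$. Summing over the moves gives
\begin{equation}\label{eq:average}
 \Phi(F)-\Phi(R)\leq\frac12\sum_{\ell\in F}\loss(\ell)+2\eta\,\OPT.
\end{equation}
An up-link that is dropped with total weight $2$ has no loss. Suppose that the halves of a two-sided link $\ell$ are dropped with total weights at least $n_1$ and $n_2$, and that the moves dropping both have total weight at least $n_{12}$. Then
\begin{equation}\label{eq:loss}
 \loss(\ell)\leq\big((4-n_1-n_2)(1-\sigma_\ell)+(2-n_{12})\sigma_\ell\big)\,c_\ell.
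\end{equation}

\subsection{Exchanging Principal Branches}

\begin{proof}[Proof of inequality (A)]
Apply Lemma~\ref{lem:parts} to every principal branch. Each cross-link of $R$ lies in two parts, whose union we take as a component. Every other part is a component by itself. Since a part contains at most one cross-link, the components partition $R$, and each meets at most two principal branches.

For every principal branch, take the move that adds all components meeting it and drops all halves assigned to these components. For every component meeting only one principal branch, also take the move that adds just this component and drops the halves assigned to it. All moves have weight $1$.

Every component is added twice, so every half of $F$ is dropped twice. The halves of an in-link are dropped together in the move of its principal branch. By~\eqref{eq:loss}, the loss is at most $sc_\ell$ for an in-link and at most $2tc_\ell$ for a cross-link. Now~\eqref{eq:average} gives (A).
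\end{proof}

\subsection{The Core and its Groups}

To remove cross-links in full, we need exchanges that extend over several principal branches. This subsection determines where these exchanges take place.

\paragraph*{The core.}
An edge is a \emph{core edge} if it and all edges above it are each covered by at least two two-sided links of $F$. The \emph{core nodes} are $r$ and the ends of the core edges. The other edges form \emph{pendant branches}: these are the branches whose top edge is not a core edge but has a core node as its upper end. This node is the \emph{anchor} of the pendant branch, and we do not regard it as lying in the branch.

A link is \emph{central} if its apex is a core node. Every other link lies in one pendant branch and does not cover its top edge. The central two-sided links of $F$ are the \emph{core links}. They include all cross-links of $F$. For a core edge $e$, let $A_e$ be the set of core links covering $e$. Then $|A_e|\geq2$.

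By Observation~\ref{obs:basic}, no half of $F$ consists of core edges only. Hence every half of $F$ has its foot in a pendant branch. A half of a core link covers the top edge of that branch. As this edge is not a core edge, each pendant branch contains the foot of at most one half of a core link.

\paragraph*{Components and partners.}
Apply Lemma~\ref{lem:parts} to every pendant branch, letting $h_0$ be the half of a core link whenever there is one. Each central link of $R$, together with the at most two parts containing it, forms a component. Every other part is a component by itself. The components partition $R$, and every half of $F$ is assigned to one of them.

If $h$ is a half of a core link $\ell$, its component contains exactly one central link. We call it the \emph{partner} of $h$. It has a foot in the same pendant branch as $h$. We call $h$ \emph{high} if $\apex(\ell)$ is a proper ancestor of the apex of the partner, and \emph{low} otherwise. These terms apply only to halves of core links. Note that the partner of a low half covers all core edges of that half.

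A link of $R$ is the partner of at most two halves. Therefore, ``belonging to the same core link'' and ``having the same partner'' define two matchings on the halves of core links. Their union is bipartite, and we fix a bipartition. An \emph{orientation} is a choice of one of its two sides, whose members are the \emph{front} halves. In each of the two orientations, every core link has exactly one front half, and different front halves have different partners.

\paragraph*{Sites and units.}
A \emph{site} is a pendant branch, or a core node that is the foot of a half of $R$. A site of the second kind is its own anchor. Every site contains the foot of a half of $R$, so a principal branch contains at most $k$ sites. Let $h$ be a half of a core link. If its partner is two-sided, the \emph{far site} of $h$ is the site containing the other foot of the partner. If the partner is an up-link, the far site is the site containing the foot of $h$.

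The two pendant branches containing the feet of a core link $\ell$ form a \emph{unit}, whose \emph{top} is $\apex(\ell)$. We identify $\ell$ with this unit. Every other site is a unit by itself, and its top is its anchor.

A site is \emph{under} a node $v$ if its anchor is $v$ or a descendant of $v$. Let $e$ be a core edge with lower end $v$. A site is \emph{under} $e$ if it is under $v$, and a unit is \emph{inside} $e$ if its top is $v$ or a descendant of $v$. Three facts follow directly from the definitions:
\begin{itemize}
\item Every link in $A_e$ has a site under $e$.
\item Every other unit with a site under $e$ is inside $e$.
\item Every link of $R$ covering $e$ has a foot in a site under $e$.
\end{itemize}

We now collect the units into groups that will be exchanged together. Let $\beta:=\eta/(16kM)$.

\begin{lemma}\label{lem:groups}
There is a number $q$, depending only on $k$ and $\beta$, such that for each orientation the following holds. The units can be partitioned into \emph{groups} of at most $q$ units, and at most $2\beta m$ principal branches can be declared \emph{bad}, such that:
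\begin{enumerate}
\item If $e$ is a core edge outside the bad branches and a group contains $A_e$, then this group contains all sites under $e$.
\item Let $\ell$ be a core link with no site in a bad branch, and let $\Gamma'$ be the group containing the far site of its front half. Then $\Gamma'$ contains $\ell$, or $\Gamma'$ has no site under $\apex(\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with one group per unit and merge groups. At all times, each group has exactly one \emph{free} unit. Every other unit has a pointer to a unit of its group, and following the pointers leads to the free unit. A free unit $U$ \emph{requests} a group $\Gamma'$ different from its own in two cases:
\begin{enumerate}
\item[(a)] $U$ is a core link $\ell$, the far site of its front half belongs to $\Gamma'$, and some unit $U'$ of $\Gamma'$ has a site under $\apex(\ell)$.
\item[(b)] $U$ is inside a core edge $f$ with $A_f\subseteq\Gamma'$. Here we let $U'$ be any link in $A_f$.
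\end{enumerate}
Granting the request merges the two groups and sets a pointer from $U$ to $U'$, so that $U$ is no longer free.

As long as more than $\beta m$ free units have a request, we perform the following round. Select one request for each of them. Divide the groups into two sides such that at least a quarter of the selected requests go from the first side to the second. A random division achieves this in expectation. Grant these requests simultaneously. When no further round is due, declare a principal branch bad if it contains a site of a free unit that still has a request. There are at most $2\beta m$ bad branches.

\emph{Size of the groups.} We start with at most $km$ groups, and each round reduces their number by more than $\beta m/4$. So there are at most $4k/\beta$ rounds. If $U$ requests $\Gamma'$, then some site of $\Gamma'$ is joined to a site of $U$ by a link of $R$, or lies in the same principal branch as a site of $U$. A group with $n$ units has at most $2n$ sites and is therefore requested by at most $4kn$ units. Hence one round increases the maximum group size from $n$ to at most $n+4kn^2$. This gives the bound $q$.

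\emph{Property 1.} Call a core edge $e$ \emph{closed} if $A_e$ lies in one group. It suffices to consider a closed edge $e$ with no closed edge above it. Indeed, once all sites under $e$ are known to lie in one group, the property follows for the closed edges below $e$.

Let $A_e\subseteq\Gamma$, and suppose that a unit $U\notin\Gamma$ has a site under $e$. Then $U$ is inside $e$. We claim that if $U$ points to $U'$, then $U'$ also has a site under $e$. This is immediate for a pointer of type (a). For a pointer of type (b), the edge $f$ is closed, and both $e$ and $f$ lie on the path from $r$ to the top of $U$. Thus $f$ equals $e$ or lies below it, and $U'$ has a site under $f$. This proves the claim.

Following the pointers, we reach a free unit that is inside $e$ and does not belong to $\Gamma$. It requests $\Gamma$ by (b). So the principal branch of $e$ is bad, a contradiction.

\emph{Property 2.} Suppose that $\ell\notin\Gamma'$ and that $\Gamma'$ has a site under $\apex(\ell)$. Then $\ell$ is not free, as it would request $\Gamma'$. Its pointer is not of type (a), as this would have put it into $\Gamma'$. Hence $\ell$ is inside a core edge $f$ such that the group of $\ell$ contains $A_f$. The edge $f$ lies in the same principal branch as $\ell$. By property~1, the group of $\ell$ contains all sites under $f$. One of them belongs to $\Gamma'$, a contradiction.
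\end{proof}

\subsection{Exchanging Groups}

\begin{proof}[Proof of inequality (B)]
Apply Lemma~\ref{lem:groups} to both orientations. A core link is \emph{frozen} if it has a site in a principal branch that is bad for at least one of them. There are at most $4\beta km\leq8\beta k\,\OPT$ frozen links. As an exception to all rules below, no half of a frozen link is ever dropped. Each frozen link has loss $2\Phi(\ell)\leq4M$, so their total loss is at most $32\beta kM\,\OPT=2\eta\,\OPT$.

\medskip\noindent\textbf{The moves.}
To \emph{use} a component means to add its links and to drop all halves assigned to it, except for the high ones. A high half is dropped only where we say so, and only in a move that uses its component. The \emph{single move} of a core link $\ell$ uses the components of both halves of $\ell$ and drops both halves.

Choose one of the two orientations uniformly at random, and make a list of moves as follows.
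\begin{enumerate}
\item For each group $\Gamma$, list its \emph{group move}. It uses every component that has a foot in a site of $\Gamma$, and it drops the high halves of the core links in $\Gamma$.
\item For each unfrozen core link that is a cross-link or has two high halves, list its single move with probability $\frac12$.
\item Consider each unfrozen core in-link $\ell$ whose front half is low and whose other half is high. Let $\Gamma'$ be the group containing the far site of the front half. If $\ell\in\Gamma'$, list the single move of $\ell$. Otherwise, call $\ell$ a \emph{guest} of $\Gamma'$.
\item For each group $\Gamma$, color the high halves of its guests by Observation~\ref{obs:vertical}, and pick one of the two colors uniformly at random. For each such half $h$ of the picked color, extend the group move of $\Gamma$ by using the component of $h$ and dropping $h$. For each such half $h$ of the other color, list a separate move that uses the component of $h$ and drops $h$.
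\end{enumerate}
The weight of a move is the expected number of times that it appears in the final list. A component has at most $2k$ links and at most $2k$ assigned halves. A group move uses at most $2qk$ components in step~1, and a group has at most $2qk$ guests. Thus all moves have bounded size.

\medskip\noindent\textbf{Feasibility.}
The pendant branches stay covered by Lemma~\ref{lem:parts}. Suppose that a listed move leaves a core edge $e$ uncovered. Then for every link in $A_e$, it drops the half covering $e$. None of these links is frozen, so $e$ is not in a bad branch. None of these halves is low, since its partner would have been added and would cover $e$. So the move drops high halves of at least two links. It must be the group move of some group $\Gamma$, and every link in $A_e$ belongs to $\Gamma$ or is a guest of $\Gamma$.

Assume first that $A_e$ contains a guest $\ell$. By property~2 of Lemma~\ref{lem:groups}, $\Gamma$ has no site under $\apex(\ell)$, and hence none under $e$. So no link of $A_e$ belongs to $\Gamma$, and all of them are guests. Their high halves cover $e$, so both colors occur among them. One of them is therefore not dropped, a contradiction.

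It follows that $A_e\subseteq\Gamma$. By property~1, $\Gamma$ contains all sites under $e$. Then the move adds every link of $R$ that covers $e$, which is again a contradiction.

\medskip\noindent\textbf{Use of the components.}
For a half $h$ of an unfrozen core link $\ell$, let $S_h$ be the event that $h$ is a front half and its far site lies in the group of $\ell$. If $h$ is high or $\ell$ is a cross-link, then the far site of $h$ is under $\apex(\ell)$. In these cases, property~2 gives $\Pr[S_h]=\frac12$.

We claim that steps 2--4 use the component of $h$ on behalf of $h$ with probability at most $\Pr[S_h]$. For a half of a link in step~2, both probabilities are $\frac12$. Now let $\ell$ be an in-link with one low and one high half. The component of its high half is used when the low half is in front, which has probability $\frac12$. For the low half $h$, only the single move in step~3 causes an additional use, and this move is listed exactly when $S_h$ occurs. In-links with two low halves cause no additional use. This proves the claim.

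All feet of a component lie in at most two sites, so step~1 uses it at most twice. If the component is that of $h$ and $S_h$ occurs, then step~1 uses it only once. For two halves with the same partner, the events $S_h$ are disjoint. Consequently, every component is used with total weight at most $2$. We raise this weight to exactly $2$ by adding moves that use just one component. These are feasible, as they drop no high half.

\medskip\noindent\textbf{Losses.}
Consider a link $\ell\in F$ that is not frozen. Each of its halves that is not high is dropped with total weight $2$. In particular, up-links have no loss. Moreover, all feet of $\ell$ lie in one group, whose group move removes $\ell$ in full.

A link treated in step~2 is removed in full with additional weight $\frac12$. If $\ell$ is an in-link with one low and one high half, the high half is dropped with additional weight $\frac12$. For at least half of this weight, the low half is dropped in the same move. This is clear for the single move. If $\ell$ is a guest of $\Gamma'$, then the group move of $\Gamma'$ uses the component of the low half and hence drops it, and the high half joins this move with probability $\frac12$.

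Inequality~\eqref{eq:loss} now gives the following bounds.
\begin{center}
\begin{tabular}{lcccc}
\toprule
link & $n_1$ & $n_2$ & $n_{12}$ & bound on $\loss(\ell)/c_\ell$\\
\midrule
in-link with no high half & $2$ & $2$ & $1$ & $s$\\
in-link with one high half & $2$ & $3/2$ & $5/4$ & $(2+s)/4$\\
in-link with two high halves & $3/2$ & $3/2$ & $3/2$ & $(2-s)/2$\\
cross-link & $3/2$ & $3/2$ & $3/2$ & $(2-t)/2$\\
\bottomrule
\end{tabular}
\end{center}
The second bound is the average of the first and the third. Inserting these bounds and the loss of the frozen links into~\eqref{eq:average} yields (B).
\end{proof}

\section{Decomposition of Instances}\label{sec:decomposition}

We reduce \WTAP to simple instances in two steps. The reduction from bounded costs is in the spirit of~\cite{Adj,GKZ,CTZ}. As we have no fractional solution to guide it, we use the shifting technique of Baker~\cite{Baker}.

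\begin{lemma}\label{lem:slices}
Let $L'\subseteq L$ and let $\Lambda\geq2$ be an integer. For each \emph{shift} $j\in\{0,\dots,\Lambda-1\}$, we can efficiently partition the edge set $P(L')$ into subtrees, called \emph{slices}, such that:
\begin{enumerate}
\item Every vertical path in a slice can be covered by at most $\Lambda$ links of $L'$.
\item Every link of $L'$ meets at most three slices, and it meets more than one for at most one shift.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d(v)$ be the minimum number of links of $L'$ needed to cover the edges of $P(L')$ on the $r$--$v$ path. This is an interval covering problem. The \emph{level} of an edge with lower end $v$ is $d(v)$, and its \emph{class} is $\lfloor(d(v)+j)/\Lambda\rfloor$. The slices are the connected components formed by the edges of $P(L')$ of a common class.

Going down a half of $\ell\in L'$, the levels do not decrease, and each of them is $d(\apex(\ell))$ or $d(\apex(\ell))+1$. This gives property~2.

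For property~1, consider a vertical path in a slice, with lowest node $v$ and smallest level $p$. Then $d(v)\leq p+\Lambda-1$. Take $d(v)$ links as in the definition of $d(v)$, and sort them from top to bottom by their first edge on the $r$--$v$ path. If one of the first $i$ links covers an edge of this path, then these $i$ links also cover all edges of $P(L')$ above it. So this edge has level at most $i$. Hence the first $p-1$ links do not meet our vertical path, and the at most $\Lambda$ other links cover it.
\end{proof}

\emph{Splitting} $L'$ means replacing each of its links by the intersections of its path with the slices, each at the original cost. A solution of the new instance gives a solution of the old one at no greater cost. For some shift, the optimum grows by a factor of at most $1+2/\Lambda$, and we can try all shifts.

\begin{lemma}\label{lem:bounded}
Suppose that for all fixed $M,K$ there is a $\rho$-approximation for $(M,K)$-simple instances. Then for all fixed $M$ and $\eps>0$ there is a $(\rho+\eps)$-approximation for \WTAP with costs in $[1,M]$.
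\end{lemma}

\begin{proof}
After splitting $L$, the slices are independent instances. Consider one of them, rooted at its top node, and let $z$ be its optimum. Compute a $2$-approximate solution $S$ by~\cite{FJ}, so that $|S|\leq2z$. Call an edge \emph{heavy} if more than $K$ links of $S$ have an endpoint below it. The heavy edges form a union of at most $2|S|/K$ paths starting at the root. By Lemma~\ref{lem:slices}, we can cover them at cost at most $4\Lambda Mz/K$, and we contract them.

Each principal branch of the resulting tree is covered by the at most $K$ links of $S$ with an endpoint below its top edge. The instance is therefore $(M,K)$-simple, and its optimum is at most $z$. The overall factor is $(1+2/\Lambda)(\rho+4\Lambda M/K)$. It is at most $\rho+\eps$ if we choose first $\Lambda$ and then $K$ large enough.
\end{proof}

For arbitrary costs, we separate the links into blocks of very different cost and process the blocks from cheap to expensive. The effect of the cheap links on the expensive ones is summarized by penalties for uncovered edges. The proof is in Appendix~\ref{app:costs}.

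\begin{restatable}{lemma}{Costs}\label{lem:costs}
Let $1\leq\rho<2$, and suppose that for every fixed $M$ there is a $\rho$-approximation for \WTAP with costs in $[1,M]$. Then for every fixed $\delta>0$ there is a $(\rho+\delta)$-approximation for \WTAP with arbitrary nonnegative costs.
\end{restatable}

Both reductions are deterministic.

\section{Computing the Solution}\label{sec:algorithm}

We first define the curve that the parameters follow. Let
\[
 w_2:=\tfrac49,\qquad w_1:=w_2/1.1^4,\qquad w_0:=0.7^2\,w_1,\qquad s_1:=\tfrac{8}{15},\qquad t_1:=2-1.1\sqrt{3/2}.
\]
The functions $s(w)$ and $t(w)$ on $[w_0,1]$ are given by the following table.
\begin{center}
\begin{tabular}{lllccc}
\toprule
interval & $s(w)$ & $t(w)$ & $ws'(w)$ & $wt'(w)$ & inequality\\
\midrule
$[w_0,w_1]$ & $s_1(w/w_1)^{1/2}$ & $t_1w/w_1$ & $s/2$ & $t$ & (A)\\
$[w_1,w_2]$ & $2-\frac43(w_2/w)^{1/4}$ & $2-w^{-1/4}$ & $(2-s)/4$ & $(2-t)/4$ & (B)\\
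$[w_2,1]$ & $w^{1/2}$ & $2-w^{-1/4}$ & $s/2$ & $(2-t)/4$ & (B)\\
\bottomrule
\end{tabular}
\end{center}
Both functions are positive, continuous and strictly increasing, and $s(1)=t(1)=1$. We have $s(w_2)=\frac23$, which is where the two terms of the maximum in (B) are equal. So on each interval, $ws'(w)$ and $wt'(w)$ are the coefficients of $\cin(F)$ and $\ccr(F)$ in the indicated inequality. We abbreviate $\Phi_{s(w),t(w)}$ by $\Phi_w$.

\begin{lemma}\label{lem:simple}
For all fixed $M,K$ and $\eps>0$, there is a deterministic polynomial time $(1.3199+\eps)$-approximation for $(M,K)$-simple instances.
\end{lemma}

\begin{proof}
Fix a small constant $\mu>0$. Choose rational numbers $w_0=u_0<u_1<\dots<u_J=1$ that include $w_1$ and $w_2$ and satisfy $u_{i+1}-u_i\leq\mu$. Choose a rational $\eta\in(0,\mu]$ with $s(u_{J-1}),t(u_{J-1})\leq1-\eta$. Let $N$ and $R$ be as in Theorem~\ref{thm:exchange}. The solution $R$ is used only in the analysis. The algorithm is as follows.
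\begin{enumerate}
\item Compute a solution $F_{-1}$ minimizing $\Phi_{s(w_0),0}$.
\item For $i=0,\dots,J-1$, start from $F_{i-1}$ and apply moves of size at most $N$ that decrease $\Phi_{u_i}$ by at least $\eta$, until there is no such move. Call the result $F_i$.
\item Return $F_{J-1}$.
\end{enumerate}

For $t=0$, replacing a cross-link by its two halves does not change the potential. So step~1 separates over the principal branches. In each of them, an optimal cover has potential at most $2KM$ and thus at most $2KM$ links, and we find it by enumeration. The initial potential is at most $2\,\OPT\leq2M|E|$. It does not grow when the parameters grow, so there are at most $2M|E|/\eta$ moves in total, and $c(F_i)\leq2\,\OPT$ for all $i$. Each move is found by enumeration. The parameters are fixed algebraic numbers, so potentials can be compared in polynomial time.

Let $\Delta_i(w):=\Phi_w(F_i)-\Phi_w(R)$. The choice of $F_{-1}$ gives
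\[
 \Phi_{w_0}(F_{-1})\leq\Phi_{s(w_0),0}(F_{-1})\leq\Phi_{s(w_0),0}(R)=\Phi_{w_0}(R)+t(w_0)\,\ccr(R),
\]
that is, $\Delta_{-1}(w_0)\leq t(w_0)\,\ccr(R)$. Step~2 ensures that $\Delta_i(u_i)\leq\Delta_{i-1}(u_i)$. On $[u_i,u_{i+1}]$, we have
\[
 \big(w\Delta_i(w)\big)'=\Big[\Delta_i(w)-ws'(w)\,\cin(F_i)-wt'(w)\,\ccr(F_i)\Big]+ws'(w)\,\cin(R)+wt'(w)\,\ccr(R).
\]
At $w=u_i$, with derivatives taken from the right, the bracket is at most $3\eta\,\OPT$ by Theorem~\ref{thm:exchange}. On the interval, the functions $s$, $t$, $ws'$ and $wt'$ are Lipschitz with an absolute constant, and both $F_i$ and $R$ cost at most $2\,\OPT$. So the bracket is at most $O(\mu)\OPT$ on the whole interval. Integrating and summing over $i$ yields
\[
 c(F_{J-1})-c(R)=\Delta_{J-1}(1)\leq a\,\cin(R)+b\,\ccr(R)+O(\mu)\OPT,
\]
where
\begin{align*}
 a&=\int_{w_0}^1ws'(w)\,dw=\frac{1-0.7^3}{3}\,w_1s_1+\frac{16}{81}\big(1-1.1^{-3}\big)+\frac{19}{81},\\
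 b&=w_0\,t(w_0)+\int_{w_0}^1wt'(w)\,dw=\frac{1+0.7^4}{2}\,w_1t_1+\frac{1-w_1^{3/4}}{3}.
\end{align*}
With $w_1=0.303561\ldots$, $t_1=0.652780\ldots$ and $w_1^{3/4}=0.408963\ldots$, we get
\[
 a<0.03546+0.04913+0.23457<0.3199,\qquad b<0.12287+0.19702<0.3199.
\]
Since $\cin(R)+\ccr(R)\leq c(R)\leq(1+\eta)\OPT$, the output costs at most $(1.3199+O(\mu))\OPT$. The lemma follows for small enough $\mu$.
\end{proof}

It remains to combine this lemma with the reductions of Section~\ref{sec:decomposition}.

\Main*

\begin{proof}
Apply Lemmas~\ref{lem:simple}, \ref{lem:bounded} and~\ref{lem:costs} in this order, each with error $10^{-5}$. The resulting factor is $1.31993<1.32$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adj} D.~Adjiashvili. Beating approximation factor two for weighted tree augmentation with bounded costs. \emph{ACM Transactions on Algorithms} 15(2), 2019. Preliminary version in SODA 2017.

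\bibitem{ABM} M.~Alimi, J.~Byrka and T.~M\"omke. The cut LP for weighted tree augmentation has integrality gap below two. arXiv:2612.37529, 2026.

\bibitem{Baker} B.~S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{Journal of the ACM} 41(1), 1994.

\bibitem{CTZ} F.~Cecchetto, V.~Traub and R.~Zenklusen. Bridging the gap between tree and connectivity augmentation: unified and stronger approaches. In \emph{STOC}, 2021.

\bibitem{CKKK} J.~Cheriyan, H.~Karloff, R.~Khandekar and J.~K\"onemann. On the integrality ratio for tree augmentation. \emph{Operations Research Letters} 36(4), 2008.

\bibitem{CN} N.~Cohen and Z.~Nutov. A $(1+\ln2)$-approximation algorithm for minimum-cost 2-edge-connectivity augmentation of trees with constant radius. \emph{Theoretical Computer Science} 489--490, 2013.

\bibitem{CDKS} V.~Cohen-Addad, M.~Drygala, N.~Klein and O.~Svensson. A strong linear programming relaxation for weighted tree augmentation. arXiv:2603.29582, 2026.

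\bibitem{FGKS} S.~Fiorini, M.~Gro\ss, J.~K\"onemann and L.~Sanit\`a. A $\frac32$-approximation algorithm for tree augmentation via Chv\'atal-Gomory cuts. arXiv:1702.05567, 2017. Conference version in SODA 2018.

\bibitem{FJ} G.~N. Frederickson and J.~J\'aJ\'a. Approximation algorithms for several graph augmentation problems. \emph{SIAM Journal on Computing} 10(2), 1981.

\bibitem{GKZ} F.~Grandoni, C.~Kalaitzis and R.~Zenklusen. Improved approximation for tree augmentation: saving by rewiring. In \emph{STOC}, 2018.

\bibitem{Kor} G.~Kortsarz. A $4/3$ ratio approximation algorithm for the tree augmentation problem by deferred local-ratio and climbing. arXiv:2601.09219, 2026.

\bibitem{KKL} G.~Kortsarz, R.~Krauthgamer and J.~R. Lee. Hardness of approximation for vertex-connectivity network design problems. \emph{SIAM Journal on Computing} 33(3), 2004.

\bibitem{KN} G.~Kortsarz and Z.~Nutov. A simplified 1.5-approximation algorithm for augmenting edge-connectivity of a graph from 1 to 2. \emph{ACM Transactions on Algorithms} 12(2), 2016.

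\bibitem{TZ} V.~Traub and R.~Zenklusen. Better-than-2 approximations for weighted tree augmentation and applications to Steiner tree. \emph{Journal of the ACM} 72(2), 2025.

\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:parts}}\label{app:parts}

\Parts*

\begin{proof}
Apply Observation~\ref{obs:vertical} to the intersections of the halves of $F$ with $Y$, starting with $h_0$. This partitions $Y$ into vertical paths $Q_h$, where $Q_h$ is covered by the half $h$ and $Q_{h_0}$ contains $e$.

For each nonempty $Q_h$, let $\ell_h\in R$ cover the top edge of $Q_h$ and, subject to this, as many edges of $Q_h$ as possible. For each edge of $Q_h$ not covered by $\ell_h$, pick a link $\ell\in R$ covering it and draw an arc from $\ell$ to $\ell_h$. By the choice of $\ell_h$, the link $\ell$ does not cover the top edge of $Q_h$. So its apex is an inner node of $Q_h$.

A node is an inner node of at most one path $Q_h$, because the edge above it then belongs to $Q_h$. Thus every link has at most one out-neighbor, and this out-neighbor has a strictly higher apex. The arcs therefore partition the links of $R$ meeting $Y$ into trees, each with exactly one link that has no outgoing arc. These trees are the parts. A link covering $e$ has no outgoing arc, so each part contains at most one such link.

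Assign $h$ to the part of $\ell_h$, or to an arbitrary part if $Q_h$ is empty. The link $\ell_{h_0}$ covers $e$, which completes property~1. Each $Q_h$ is covered both by $h$ and by the part of $h$, which gives property~2.
\end{proof}

\section{Proof of Lemma~\ref{lem:costs}}\label{app:costs}

\Costs*

Let $\Lambda$ be a large constant integer and $\eps:=1/\Lambda$. We assume that $\rho':=\rho(1+2\eps)/(1-2\eps)$ is at most $2$. We first extend the given algorithm to a problem in which edges may stay uncovered at a penalty.

\begin{claim}\label{cl:penalties}
Let $M$ be fixed. Given link costs in $[1,M]$ and penalties $p\in[0,M]^E$, we can efficiently find a set of links $X$ that minimizes $\val(X):=c(X)+p(E\setminus P(X))$ up to the factor $\rho'$.
\end{claim}

\begin{proof}
Let $D(v)$ be the total penalty on the $r$--$v$ path. For $x\in[0,\eps)$ and an edge $e$ with upper end $u$ and lower end $v$, let
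\[
 p'_e:=\eps\Big(\Big\lfloor\frac{D(v)+x}{\eps}\Big\rfloor-\Big\lfloor\frac{D(u)+x}{\eps}\Big\rfloor\Big).
\]
As a function of $x$, the sum $p'(E)$ is piecewise constant, has at most $|V|$ breakpoints, and has average $p(E)$. So we can find $x$ with $\gamma:=p(E)-p'(E)\geq0$.

On any vertical path, the sums of $p$ and $p'$ differ by at most $\eps$. By Observation~\ref{obs:vertical}, $P(X)$ is a disjoint union of at most $2|X|$ vertical paths. Hence the objective $\val'$ for the penalties $p'$ satisfies $|\val'(X)+\gamma-\val(X)|\leq2\eps\val(X)$ for all $X$.

Contract the edges with $p'_e=0$, and give each other edge a parallel link of cost $p'_e$. This is a \WTAP instance with costs in $[\eps,M+\eps]$. After scaling, the given algorithm finds a set $X$ that minimizes $\val'$ up to the factor $\rho$. For every $X^*$, we obtain
\[
 (1-2\eps)\val(X)\leq\val'(X)+\gamma\leq\rho\big(\val'(X^*)+\gamma\big)\leq\rho(1+2\eps)\val(X^*).\qedhere
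\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:costs}]
We buy the links of cost zero, contract the edges they cover, and scale the other costs to integers.

\medskip\noindent\textbf{Blocks.}
Let $\theta:=\Lambda^3$ and $g:=\Lambda^4$. For a residue $j$ modulo $g$, multiply by $\theta$ the cost of every link with $\lfloor\log_\theta c_\ell\rfloor\equiv j$. For some $j$, this increases the optimum by a factor of at most $1+\theta/g=1+\eps$, and we try all $j$. Afterwards, no link has residue $j$. So the links fall into nonempty blocks $L_1,\dots,L_n$, with numbers $M_1,\dots,M_n$, such that the costs in $L_i$ lie in $[M_i/\theta^g,M_i]$ and all costs in later blocks are at least $\theta M_i$.

Apply Lemma~\ref{lem:slices} to each block, using the same shift for all blocks, and split the links. For some shift, this loses another factor of at most $1+2\eps$. Now every link of $L_i$ lies in one slice of $L_i$.

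Let $H_i:=\Lambda^2M_i$. Any vertical path in a slice of $L_i$ can be covered by links of $L_i$ at cost at most $\Lambda M_i=\eps H_i$. For $X\subseteq L$, write $X_i:=X\cap L_i$ and $X_{>i}:=X_{i+1}\cup\dots\cup X_n$. Since $M_{i+1}\geq\theta M_i$, a link $\ell\in L_j$ satisfies $\sum_{i<j}H_i\leq2\Lambda^2c_\ell/\theta=2\eps c_\ell$. Hence
\begin{equation}\label{eq:geometric}
 \sum_{i=1}^nH_i\,|X_{>i}|\leq2\eps\,c(X).
\end{equation}

\medskip\noindent\textbf{Replacing a block by penalties.}
We define penalties $p_1,\dots,p_{n+1}\in[0,\infty]^E$, starting with $p_1\equiv\infty$, and we write $\pi_i(X):=p_i(E\setminus P(X))$. Suppose that $p_i$ is known, and let $H:=H_i$. For a subset $Z$ of a slice $\Pi$ of $L_i$, let
\[
 o(Z):=\min_{X\subseteq L_i}\ c(X)+p_i(Z\setminus P(X)).
\]
Every edge of $\Pi$ can be covered at cost at most $M_i$, so the penalties may be capped at $M_i$ in this problem. By Claim~\ref{cl:penalties}, we can compute a solution for $\Pi$ of value $\hat o(\Pi)\leq\rho'o(\Pi)$. Call $\Pi$ \emph{small} if $\hat o(\Pi)\leq H$. In a small slice, we can compute any $o(Z)$ exactly, because an optimal solution has at most $\Lambda^2\theta^g$ links.

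A slice is \emph{below} an edge $e$ if all of its edges are strictly below $e$. Let $W$ be the set of edges $e$ for which the slices below $e$ have total $\hat o$-value at least $H$. Then $W$ is a possibly empty subtree containing the root. Let $\lambda$ be the number of its \emph{lowest} edges, those with no edge of $W$ below them.

Call $\Pi$ \emph{active} if it is small and $W\cap\Pi$ is a nonempty vertical path. In this case, let $e_\Pi$ be the lowest edge of that path and let $\kappa_\Pi:=o(\Pi\setminus W)$. For all other slices, let $\kappa_\Pi:=o(\Pi)$. Define $p_{i+1}(e_\Pi):=o(\Pi)-\kappa_\Pi$ for active $\Pi$. Let $p_{i+1}$ be zero on all other edges of $P(L_i)$ and equal to $p_i$ outside $P(L_i)$. All new penalties are integers of size at most $H$ and can be computed in polynomial time.

Let $\kappa_i:=\sum_\Pi\kappa_\Pi$. The slices below a lowest edge of $W$ are not active, and different lowest edges have different slices below them. As $\rho'\leq2$, it follows that
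\begin{equation}\label{eq:leaves}
 \lambda H\leq2\kappa_i.
\end{equation}

Fix a set $Y\subseteq L_{i+1}\cup\dots\cup L_n$. We show that we can efficiently find $X_i\subseteq L_i$ with
\begin{equation}\label{eq:upper}
 c(X_i)+\pi_i(X_i\cup Y)\leq\rho'\kappa_i+\pi_{i+1}(Y)+H|Y|,
\end{equation}
and that every $X_i\subseteq L_i$ satisfies
\begin{equation}\label{eq:lower}
 c(X_i)+\pi_i(X_i\cup Y)\geq(1-8\eps)\kappa_i+\pi_{i+1}(Y)-12H|Y|.
\end{equation}
The edges outside $P(L_i)$ contribute equally to both sides, so we only compare the slices. The smallest possible contribution of $\Pi$ to the left-hand sides is $o(\Pi\setminus P(Y))$. Let $\tau_\Pi$ be its contribution to $\kappa_i+\pi_{i+1}(Y)$. Then $\tau_\Pi=o(\Pi\setminus W)$ if $\Pi$ is active and $Y$ covers $e_\Pi$, and $\tau_\Pi=o(\Pi)$ otherwise. Note that a node is an inner node of the path $W\cap\Pi$ for at most one active slice $\Pi$.

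\medskip\noindent\textbf{Proof of~\eqref{eq:upper}.}
In a slice that is not active, use the solution of value $\hat o(\Pi)\leq\rho'\kappa_\Pi$. In an active slice, use an optimal solution for $\Pi\setminus P(Y)$. Its value is at most $\tau_\Pi$, unless $Y$ covers $e_\Pi$ but not all of $W\cap\Pi$. In that case, the apex of a link of $Y$ is an inner node of $W\cap\Pi$. This happens for at most $|Y|$ slices, and each of them contributes at most $H$.

\medskip\noindent\textbf{Proof of~\eqref{eq:lower}.}
Let $W^+$ consist of $W$ and the paths from $r$ to all endpoints of links in $Y$. This subtree contains $P(Y)$ and has $\lambda^+\leq\lambda+2|Y|$ lowest edges. Let $\nu_\Pi$ be the number of lowest edges of the subtree $W^+\cap\Pi$, which is thus a union of $\nu_\Pi$ vertical paths. We call $\tau_\Pi-o(\Pi\setminus P(Y))$ the \emph{error} of $\Pi$. Since $\tau_\Pi\leq o(\Pi)$, the error is at most $\eps H\nu_\Pi$ and also at most $\hat o(\Pi)$. We bound the total error in four cases, which together cover all slices.
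\begin{enumerate}
\item \emph{Slices with $\nu_\Pi\geq2$.} In a rooted tree with $\nu\geq1$ lowest edges, summing the number of children minus one over the nodes with children gives $\nu-1$. As the slices are edge-disjoint, the numbers $\nu_\Pi-1$ of these slices sum to at most $\lambda^+$. Their total error is at most $2\eps H\lambda^+$.

\item \emph{Slices with $\nu_\Pi\leq1$ that are not small.} Each has error at most $\eps H\leq\eps\hat o(\Pi)\leq2\eps\kappa_\Pi$. The total is at most $2\eps\kappa_i$.

\item \emph{Small slices containing an edge of $W^+\setminus W$.} This set is a union of at most $2|Y|$ vertical paths. Consider one of them, with top edge $e\notin W$. A slice sharing an edge with it contains $e$ or is below $e$. The small slices of these two kinds have total $\hat o$-value at most $2H$. The total error is at most $4H|Y|$.

\item \emph{Small slices with $\nu_\Pi\leq1$ and $W^+\cap\Pi=W\cap\Pi$.} There is no error if $Y$ covers no edge of $\Pi$. Otherwise, $\Pi$ is active and $P(Y)\cap\Pi\subseteq W$. If $Y$ covers $e_\Pi$, the error is at most zero. If not, a half of a link of $Y$ ends at an inner node of $W\cap\Pi$ or leaves this path there. That node is an endpoint of a link of $Y$ or has at least two children in $W^+$. The total error is at most $\eps H(2|Y|+\lambda^+)$.
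\end{enumerate}
By~\eqref{eq:leaves}, all errors sum to at most
\[
 \eps H\big(3\lambda+8|Y|\big)+2\eps\kappa_i+4H|Y|\leq8\eps\kappa_i+12H|Y|.
\]

\medskip\noindent\textbf{The solution.}
Let $\kappa:=\sum_i\kappa_i$, and let $X^*$ be an optimal solution of the modified instance. We have $\pi_1(X^*)=0$. Applying~\eqref{eq:lower} to $X_i^*$ and $Y=X^*_{>i}$ for $i=1,\dots,n$, and using~\eqref{eq:geometric}, gives
\[
 (1-8\eps)\kappa+\pi_{n+1}(\emptyset)\leq(1+24\eps)\,c(X^*).
\]
In particular, $\pi_{n+1}(\emptyset)$ is finite. After computing all penalties, the algorithm constructs $X_n,\dots,X_1$ in this order by~\eqref{eq:upper}, with $Y=X_{>i}$. Their union $X$ satisfies
\[
 (1-2\eps)\,c(X)+\pi_1(X)\leq\rho'\kappa+\pi_{n+1}(\emptyset)\leq\rho'\,\frac{1+24\eps}{1-8\eps}\,c(X^*).
\]
Thus $\pi_1(X)$ is finite, which means that $X$ covers $E$. Since $c(X^*)\leq(1+\eps)(1+2\eps)\OPT$, the cost of $X$ is at most $(\rho+O(\eps))\OPT$. This is at most $(\rho+\delta)\OPT$ for large enough $\Lambda$.
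\end{proof}

\end{document}
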